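\documentclass[11pt,twoside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title[Liouville theorems for CR invariant equations]{Liouville theorems for fully nonlinear CR invariant equations on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\e}{\varepsilon}
\newcommand{\Hn}[1]{|#1|_{H}}
\newcommand{\Hg}{\nabla_{\!H}}
\newcommand{\Hs}{\nabla_{\!H,s}^2}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\h}{\mathbf H}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\Un}{\mathcal U(n)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ic}[2]{\langle #1,#2\rangle_{\C}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
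\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}

\begin{document}

\begin{abstract}
In this paper we prove Liouville theorems for fully nonlinear CR invariant equations on the Heisenberg group $\h^n$, with no assumption of symmetry, finite energy or growth. For every $1\le k\le n$ we construct an elliptic and variational CR analogue of the $\sigma_k$--Yamabe equation, and we show that its positive admissible entire solutions are the Jerison--Lee bubbles. For the degenerate CR invariant equation defined by an arbitrary elliptic cone, we find the necessary and sufficient condition under which all positive entire viscosity solutions are constant. We also prove local first and second derivative estimates for concave homogeneous CR invariant equations, assuming only an upper bound on the solution.
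\end{abstract}

\maketitle

\section{\textbf{Introduction and main results}}

Since the work of Jerison and Lee \cite{JL}, conformal geometry has served as a guide to CR geometry, with the Heisenberg group $\h^n$ in the place of Euclidean space. In both settings, the analysis of curvature equations rests on the classification of their entire solutions on the flat model.

For the Yamabe equation this classification is due to Obata \cite{Ob} and to Caffarelli, Gidas and Spruck \cite{CGS}. Viaclovsky \cite{Via} introduced the $\sigma_k$--Yamabe equation, found its variational structure and classified its solutions on the sphere. The assumption at infinity was removed by Chang, Gursky and Yang \cite{CGY} for $\sigma_2$ in dimension four, and by A. Li and Y.Y. Li \cite{LL1,LL2} in general. Y.Y. Li \cite{Li} proved the Liouville theorem for the degenerate equations; it was extended to continuous solutions in \cite{LNW} and given its sharp form by Chu, Y.Y. Li and Z. Li \cite{CLL}. Local derivative estimates go back to Guan and Wang \cite{GW}.

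On $\h^n$ the semilinear case is now understood. Jerison and Lee \cite{JL} classified the finite energy solutions of the CR Yamabe equation. Catino, Y.Y. Li, Monticelli and Roncoroni \cite{CLMR} removed the energy assumption for $n=1$. For $n\ge2$, after partial results in \cite{CLMR,FV}, it was removed by J. Li \cite{JLi} and, as reported there, independently by J.-H. Li, Y.-L. Liu and X.-N. Ma.

The fully nonlinear CR invariant equations were characterized by Y.Y. Li and Monticelli \cite{LM}, who also proved comparison principles for them; see also \cite{LW}. In Euclidean space such principles lead to Liouville theorems through the method of moving spheres, but no CR inversion fixes a hypersurface pointwise. The classification results known to us require additional structure. B. Wang \cite{Wa} treated cylindrically symmetric solutions. Barbosa, Carneiro and Montenegro \cite{BCM} studied $\sigma_k$ of the pseudohermitian Schouten tensor, and obtained a variational property and an Obata type theorem when the Cotton tensor vanishes.

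The purpose of this paper is to prove Liouville theorems and local estimates without such restrictions.

\subsection{\textbf{Degenerate CR invariant equations}}

Let $J=\left(\begin{smallmatrix}0&I_n\\-I_n&0\end{smallmatrix}\right)$, $I=I_{2n}$ and $Q=2n+2$. We write points of $\h^n$ as $\xi=(z,t)$, with $z=(x,y)\in\R^{2n}$, and we set
$$(z,t)\circ(z',t')=\big(z+z',\,t+t'+2\ip{Jz}{z'}\big),\qquad\delta_\lambda(z,t)=(\lambda z,\lambda^2t).$$
The norm $\Hn\xi=(|z|^4+t^2)^{1/4}$ defines the distance $d_H(\xi,\eta)=\Hn{\eta^{-1}\circ\xi}$, whose balls we denote by $D_R(\xi)$, with $D_R=D_R(0)$. The left invariant horizontal gradient is $\Hg=\nabla_z+2Jz\,\partial_t$. The Heisenberg hessian is $\Hg^2u=\Hs u+2u_tJ$, where $\Hs u$ is symmetric, and its trace is $\Delta_Hu$. We regard $\Un$ as the group of orthogonal matrices commuting with $J$.

By \cite{LM}, the second order CR invariant operators are functions of the symmetric matrix
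$$A^u=-\frac{2\,u^{-\frac{Q+2}{Q-2}}}{Q-2}\Hs u+\frac{2\,u^{-\frac{2Q}{Q-2}}}{(Q-2)^2}\Big(Q\,\Hg u\otimes\Hg u-2J\Hg u\otimes J\Hg u-|\Hg u|^2I\Big).$$
Let $\Sigma$ be a nonempty, open, proper subset of the space $\mathcal S^{2n\times2n}$ of real symmetric matrices, such that
\begin{equation}\label{cone}
\begin{array}{rl}
\text{i)}&A\in\Sigma,\ c>0,\ O\in\Un\ \Longrightarrow\ c\,O^TAO\in\Sigma,\\
\text{ii)}&A\in\overline\Sigma,\ B>0\ \Longrightarrow\ A+B\in\Sigma.
\end{array}
\end{equation}
Notice that $0\in\partial\Sigma$. No convexity, smoothness or uniform ellipticity is assumed.

\begin{defn}
A positive continuous function $u$ is a viscosity solution of $A^u\in\partial\Sigma$ if, for every positive $\varphi\in\mathcal C^2$, one has $A^\varphi\in\overline\Sigma$ where $\varphi$ locally touches $u$ from below, and $A^\varphi\notin\Sigma$ where it locally touches $u$ from above.
\end{defn}

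Let $A_*$ be the diagonal matrix with $1$ in place $1$, with $-3$ in place $n+1$, and with $-1$ in all other places.

\begin{thm}\label{A}
Let $\Sigma$ satisfy \eqref{cone} and $A_*\notin\partial\Sigma$. Every viscosity solution of $A^u\in\partial\Sigma$ in $D_R$ is locally Lipschitz, and
$$|\Hg\log u|^2+|\partial_t\log u|\le C(\Sigma)R^{-2}\qquad\text{a.e. in }D_{R/4}.$$
In particular, every viscosity solution on $\h^n$ is constant.
\end{thm}

The condition is necessary: if $A_*\in\partial\Sigma$, then $u=e^{x_1}$ is an entire solution.

\subsection{\textbf{Local estimates}}

Assume now that
\begin{equation}\label{conc}
\begin{array}{l}
\Sigma\text{ is convex, and }\cF\in\mathcal C^0(\overline\Sigma)\text{ is concave, homogeneous of degree one,}\\
\text{invariant under conjugation by }\Un,\text{ positive in }\Sigma\text{ and zero on }\partial\Sigma.
\end{array}
\end{equation}
This covers the elementary symmetric functions of the eigenvalues $\lambda(A^u)$ proposed in \cite{LM}, as well as the operators of \cite{BCM}.

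\begin{thm}\label{B}
Assume \eqref{cone} and \eqref{conc}. Let $u\in\mathcal C^4(D_R)$ satisfy $0<u\le R^{-n}$, $A^u\in\Sigma$ and $\cF(A^u)=1$. Then
$$|\Hg\log u|^2+|\Hg^2\log u|\le C(\Sigma,\cF)R^{-2}\qquad\text{in }D_{R/2}.$$
\end{thm}

\subsection{\textbf{The $\sigma_k$--Yamabe equation on $\h^n$}}

The operators $\sigma_k(\lambda(A^u))$, $k\ge2$, lack the divergence structure of their Riemannian models. We restore it by averaging over Lagrangian subspaces. Let $[A]_j$ denote the upper left $j\times j$ block of $A$. We define the \emph{Lagrangian eigenvalues} $\mu(A)=(\mu_1,\dots,\mu_n)$ of $A\in\mathcal S^{2n\times2n}$ by
$$\prod_{j=1}^n(\lambda-\mu_j)=\int_{\Un}\det\big(\lambda I_n-[O^TAO]_n\big)\,dO,$$
where $dO$ is the Haar probability measure. For $1\le k\le n$ we set
\begin{equation}\label{sk}
s_k(A)=\binom nk^{-1}\sigma_k(\mu(A))=\int_{\Un}\det[O^TAO]_k\,dO,\qquad\Sigma_k=\{s_1>0,\dots,s_k>0\},
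\end{equation}
and $s_0=1$. For instance,
$$s_1=\frac{\tr A}{2n},\qquad s_2=\frac{(2n+1)\big((\tr A)^2-\tr A^2\big)+3\tr(JAJA)}{8n(n^2-1)}.$$
By \cite{LM} the operators $s_k(A^u)$ are CR invariant, and by Remark \ref{var} they are variational. The next result says that they are elliptic on convex cones.

\begin{thm}\label{C}
The Lagrangian eigenvalues of a real symmetric matrix are real. For $1\le k\le n$, the cone $\Sigma_k$ and the function $s_k^{1/k}$ satisfy \eqref{cone} and \eqref{conc}.
\end{thm}

The \emph{bubbles} of Jerison and Lee are the functions $\lambda^nU(\delta_\lambda(\xi_0^{-1}\circ\xi))$, with $\lambda>0$, $\xi_0\in\h^n$ and
$$U(z,t)=2^{n/2}\big((1+|z|^2)^2+t^2\big)^{-n/2}.$$
They satisfy $A^u=I$. Our main result is the following.

\begin{thm}\label{D}
Let $1\le k\le n$, and let $u\in\mathcal C^2(\h^n)$ be a positive solution of
\begin{equation}\label{eq}
\sigma_k(\mu(A^u))=\binom nk,\qquad A^u\in\Sigma_k\qquad\text{in }\h^n.
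\end{equation}
Then $u$ is a bubble.
\end{thm}

For $k=1$ this is the theorem of \cite{CLMR,JLi}. For $k\ge2$ it is new even for solutions which extend smoothly to the CR sphere. The core of the proof is a fully nonlinear identity of Jerison--Lee type, Proposition \ref{JL}. To use it without information at infinity we follow the strategy of J. Li \cite{JLi}, who isolates the bubbles by a barycentre identity and then quantizes the defect. In our setting these steps rely on Theorem \ref{B}, which in turn relies on Theorem \ref{A}.

\begin{rem}
The proof of Theorem \ref{D} uses the divergence structure in an essential way. For general $\cF$, and in particular for $\sigma_k(\lambda(A^u))$ with $k\ge2$, we obtain Theorems \ref{A} and \ref{B}, but we do not classify the solutions of $\cF(A^u)=1$.
\end{rem}

Section \ref{pre} contains the basic formulae. Theorems \ref{A}, \ref{B}, \ref{C} and \ref{D} are proved in sections \ref{secA}, \ref{secB}, \ref{secC} and \ref{secD} respectively. Three technical lemmas are postponed to section \ref{app}.

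\section{\textbf{Notation and preliminary facts}}\label{pre}

\subsection{\textbf{Two expressions for $A^u$}}

Throughout the paper $u=e^{nf}$ and $w=e^{-2f}$. Substitution gives
\begin{align}
A^u&=e^{-2f}B[f],& B[f]&:=-\Hs f+q(\Hg f),\label{Bf}\\
A^u&=\cA[w],& \cA[w]&:=\tfrac12\Hs w-w^{-1}N(\Hg w),\label{Aw}
\end{align}
where
$$q(v)=v\otimes v-Jv\otimes Jv-\tfrac12|v|^2I,\qquad N(v)=\tfrac14(v\otimes v+Jv\otimes Jv)+\tfrac18|v|^2I.$$
For $v\ne0$, the matrix $q(v)$ is conjugate under $\Un$ to $\frac12|v|^2A_*$. Since $N\ge0$, the map $\cA$ is concave and homogeneous of degree one, so that
\begin{equation}\label{super}
\cA[w_1+w_2]\ge\cA[w_1]+\cA[w_2].
\end{equation}
From \eqref{Aw} one finds $\cA[\Hn\xi^4]=0$ for $\xi\neq0$, and $\cA[U^{-2/n}]=I$. Finally,
\begin{equation}\label{trace}
-\Delta_Hu=2n^2s_1(A^u)\,u^{1+2/n}.
\end{equation}

\subsection{\textbf{A moving frame}}\label{frame}

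The formulae of this subsection come from the classical light cone model of the CR sphere, and are used only in section \ref{secD}. We identify $\R^{2n}$ with $\C^n$ so that $J$ is multiplication by $i$. The Hermitian product is then $\ic V{V'}=\ip V{V'}+i\ip V{JV'}$. On $\C\oplus\C^n\oplus\C$ we use the Hermitian form
$$\big((a,V,b),(a',V',b')\big)=\ic V{V'}-a\bar b'-b\bar a'.$$
Let $\X_0=(1,z,\frac12(|z|^2+it))$, $\Y_0=(0,0,1)$ and $\Z_0V=(0,V,\ic Vz)$. Then $d\X_0=\Z_0dz+i\theta_0\Y_0$, where $\theta_0=\frac12dt-\ip{Jz}{dz}$. Given a smooth $f$, put $v=\Hg f$, $A=A^u$ and
$$\X=e^f\X_0,\qquad\Z V=\Z_0V+\ic Vv\X_0,\qquad\Y=e^{-f}\big(\Y_0+\Z_0v+(\tfrac12|v|^2-2if_t)\X_0\big).$$
The vectors $\X,\Y$ are null, $(\X,\Y)=-1$, and $\Z$ is an isometry onto their orthogonal complement. Differentiating, we get
\begin{equation}\label{str}
\begin{gathered}
d\X=i\varpi\X+\Z\omega+i\theta\Y,\qquad d\Y=i\varpi\Y+\Z\omega'+i\theta'\X,\\
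d(\Z V)=\Z(\nabla V+i\varpi V)+\ic V{\omega'}\X+\ic V\omega\Y.
\end{gathered}
\end{equation}
Here $\varpi,\theta'$ are real one--forms, $\theta=e^{2f}\theta_0$, and $\nabla$ is a unitary connection on $\C^n$--valued functions. Modulo $\theta$ one has
$$\omega=e^fdz,\qquad\omega'=-A\omega,\qquad\nabla V=dV+\ic Vv\,dz-\ic V{dz}\,v+\ip{dz}{Jv}JV.$$
We identify horizontal vectors with $\R^{2n}$ through $\omega$, and we write $\nabla_i=\nabla_{e_i}$. Thus $\nabla\chi=e^{-f}\Hg\chi$ for a scalar function $\chi$, and
$$\dv W:=\sum_i\ip{\nabla_iW}{e_i}=e^{-Qf}\,\Hg\cdot\big(e^{(Q-1)f}W\big).$$
We may therefore integrate by parts with respect to $dm=e^{Qf}d\xi$.

Applying $d$ to the first line of \eqref{str} gives
$$d\theta=-\sum_i(J\omega)_i\wedge\omega_i,\quad d^\nabla\omega=\theta\wedge J\omega',\quad d^\nabla\omega'=\theta'\wedge J\omega,\quad\sum_i\omega_i\wedge\omega_i'=\theta\wedge\theta'.$$
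Define the vector $G$ by $\omega'=-A\omega-G\theta$. By the last relation, $\theta'=\ip G\omega+S\theta$ for some function $S$. Let $T$ be the field with $\theta(T)=1$ and $\omega(T)=0$. Evaluating the third relation on two horizontal vectors $V,V'$, and then on $T,V$, we obtain
\begin{align}
(\nabla_VA)V'-(\nabla_{V'}A)V&=2\ip{JV}{V'}G-\ip GVJV'+\ip G{V'}JV,\label{cod}\\
\nabla_VG&=(\nabla_TA+SJ-AJA)V.\label{codT}
\end{align}

\begin{lem}\label{umb}
If $u$ is smooth and $A^u=I$ on $\h^n$, then $u$ is a bubble.
\end{lem}

\textbf{Proof:} Taking $V=G$ and $V'=JG$ in \eqref{cod} gives $G=0$, and then \eqref{codT} gives $S=1$. Hence $d(\X+\Y)=i(\varpi+\theta)(\X+\Y)$. So $\X+\Y$ is a unimodular multiple of a constant vector $\ee$ with $(\ee,\ee)=-2$, and $e^{-f}=|(\X_0,\ee)|$. Up to a phase, $\ee=\sqrt2\lambda\big(\X_0(\xi_0)+\frac1{2\lambda^2}\Y_0\big)$ for some $\lambda>0$ and $\xi_0\in\h^n$. This gives the bubble with these parameters. $\qquad\Box$

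\section{\textbf{Proof of Theorem \ref{A}}}\label{secA}

By \eqref{Bf} the equation reads $B[f]\in\partial\Sigma$. It is preserved by left translations, dilations and the addition of constants. Let $\iota=1$ if $A_*\in\Sigma$, and $\iota=-1$ if $A_*\notin\overline\Sigma$. In this section $C$ and the constants in $O(\cdot)$ depend only on $\Sigma$.

\begin{lem}\label{bar}
Let $f$ be a viscosity solution near $\overline{D_R}$, with $R\ge2$. Then
$$\iota f(\xi)\le\max_{\overline{D_{1/2}}}\iota f+C+2\log(1+\Hn\xi)\qquad\text{in }D_{R/2}.$$
\end{lem}

\textbf{Proof:} Let $f_0=-2\log\Hn\xi$ and $v=\Hg f_0$, so that $\Hs f_0=q(v)$. For $\kappa>0$ set
$$\varphi=-\frac\iota\kappa\log\big(e^{\kappa f_0}-R^{-2\kappa}\big),\qquad\gamma=\frac{e^{\kappa f_0}}{e^{\kappa f_0}-R^{-2\kappa}}>1.$$
Then $B[\varphi]=(\gamma^2+\iota\gamma)q(v)-\iota\kappa(\gamma^2-\gamma)v\otimes v$. If $\kappa=\kappa(\Sigma)$ is small, this matrix lies in $\overline\Sigma$ when $\iota=1$, and outside $\Sigma$ when $\iota=-1$.

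The function $\iota(f-\varphi)$ tends to $-\infty$ at $\partial D_R$. We claim that its maximum over $D_R\setminus D_{1/2}$ is attained on $\partial D_{1/2}$. Otherwise, define $\varphi_\e$ on a sufficiently large compact subannulus by $e^{-2\varphi_\e}=e^{-2\varphi}+\iota\e U^{-2/n}$. For small $\e>0$, the function $\iota(f-\varphi_\e)$ has an interior maximum. At that point we use \eqref{super}. If $\iota=1$, it gives $\cA[e^{-2\varphi_\e}]\ge\cA[e^{-2\varphi}]+\e I\in\Sigma$, contradicting the equation. If $\iota=-1$, it gives $\cA[e^{-2\varphi}]\ge\cA[e^{-2\varphi_\e}]+\e I\in\Sigma$, contradicting the choice of $\kappa$.

The lemma follows, since $0\le\iota\varphi-2\log\Hn\xi\le C$ in $D_{R/2}\setminus\{0\}$. $\qquad\Box$

\medskip
We now double the variables, in the manner of Ishii and Lions \cite{IL}. The horizontal spaces at the two points will be matched by a dilation and a rotation. The rotation is what controls the derivative in $t$.

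\medskip
\textbf{Proof of Theorem \ref{A}:} We may assume $R=1$. Let $K=K(\Sigma)$ be large, and put
$$\|(z,t)\|=(|z|^2+t^2/K)^{1/2},\qquad\rho(\xi)=\tfrac12-\Hn\xi.$$
Consider the inequality
\begin{equation}\label{P}
f\big(\xi\circ\delta_{r\rho(\xi)}\zeta\big)-f(\xi)\le\varsigma+\|\zeta\|+\|\zeta\|^2\qquad\text{for all }\Hn\xi\le\tfrac12,\ \Hn\zeta\le1.
\end{equation}
We claim that there is $r_0=r_0(\Sigma)\in(0,1)$ such that \eqref{P} holds for every solution, for $r=r_0$ and for all $\varsigma\in(0,r_0]$. Letting $\varsigma\to0$ then proves the theorem.

\emph{Step 1: rescaling.} Suppose that the claim is false. The maximum of the left side minus the right side of \eqref{P} is continuous in $r$, and negative at $r=0$. Hence there are solutions $f_j$ and numbers $r_j,\varsigma_j\in(0,1/j]$ for which \eqref{P} holds, with equality at some $(\xi_j,\zeta_j)$. Necessarily $\rho(\xi_j)>0$ and $s:=\|\zeta_j\|>0$. From now on we write $\varsigma=\varsigma_j$ and
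$$f(\xi)=f_j\big(\xi_j\circ\delta_{r_j\rho(\xi_j)}\xi\big)-f_j(\xi_j),$$
and $o(1)$ refers to $j\to\infty$ with $K$ fixed. Then $f$ is a solution near $\overline{D_j}$, with $f(0)=0$ and $f(\zeta_j)=\varsigma+s+s^2$. Since $\rho$ is $1$--Lipschitz for $d_H$,
\begin{equation}\label{P2}
f(\xi\circ\zeta)-f(\xi)\le\varsigma+(1+o(1))\big(\|\zeta\|+\|\zeta\|^2\big)\qquad\text{for }\Hn\zeta\le\tfrac34,
\end{equation}
locally uniformly in $\xi$. We apply this twice to the Euclidean half $\frac12\zeta_j$, which satisfies $\frac12\zeta_j\circ\frac12\zeta_j=\zeta_j$. The result is $s+s^2\le\varsigma+(1+o(1))(s+s^2/2)$, and so $s\to0$.

\emph{Step 2: an interior maximum.} By \eqref{P2}, $|f|\le C$ on $\overline{D_{1/2}}$. Lemma \ref{bar} then gives $e^{\iota f}\le C(1+\Hn\xi)^2$ in $D_{j/2}$. The function $\beta=(1+\Hn\xi^4)^{1/4}-1$ has bounded horizontal derivatives of orders one and two. Set
$$\chi=K^{-3/4}\exp\Big(\frac{\iota f-\beta/K}{10}\Big).$$
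Then $\chi\le CK^{-3/4+1/5}=CK^{-11/20}$ in $D_{j/2}$. Moreover $\chi\le\frac14K^{-3/4}$ on $\partial D_{R_1}$, for some $R_1=R_1(K)$ and all large $j$. We maximize
$$f(\eta)-\wt f(\xi)-\pi(\xi,\eta),\qquad\wt f:=f-s\chi,\qquad\pi:=\frac{\|\xi^{-1}\circ\eta\|^2}{2s},$$
over $\xi\in\overline{D_{R_1}}$ and $\|\xi^{-1}\circ\eta\|\le2s$. Comparing with the value at $(0,\zeta_j)$ and using \eqref{P2}, we find that a maximum point $(\xi,\eta)$ satisfies
$$\tfrac12\big(s^{-1}\|\xi^{-1}\circ\eta\|-1\big)^2\le\chi(\xi)-K^{-3/4}+o(1).$$
Write $\xi^{-1}\circ\eta=(sV,sK\tau)$ and $m=\chi(\xi)/10$. If $K$, and then $j$, are large, it follows that the maximum is interior and that
\begin{equation}\label{range}
\tfrac14\le|V|^2+K\tau^2\le\tfrac94,\qquad\tfrac1{20}K^{-3/4}\le m\le CK^{-11/20}.
\end{equation}

\emph{Step 3: the contradiction.} Let $\Lambda=I+s(aI+bJ)$, where $a,b=O(1)$ will be chosen below. For $Z\in\R^{2n}$, move $\xi$ and $\eta$ along the straight lines $\xi\circ(\e Z,0)$ and $\eta\circ(\e\Lambda Z,0)$. Then $\xi^{-1}\circ\eta$ becomes
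$$\Big(sV+\e(\Lambda Z-Z),\ sK\tau+2\e s\ip{JV}{Z+\Lambda Z}-2\e^2sb|Z|^2\Big).$$
The second derivative of $\pi$ at $\e=0$ is therefore at most $s(\mathcal E+O(s))|Z|^2$, where
$$\mathcal E=a^2+b^2-4b\tau+16|V|^2/K.$$
The theorem on sums \cite[Theorem 3.2]{CIL} provides a limiting superjet of $f$ at $\eta$ and a limiting subjet of $\wt f$ at $\xi$. Their gradients are $D_\eta\pi$ and $-D_\xi\pi$, and the difference of their quadratic forms is bounded above by $D^2\pi$, up to an arbitrarily small error. Their horizontal parts $(v',M')$ and $(\wt v,\wt M)$ thus satisfy
$$v'=V+2s\tau JV,\qquad\wt v=V-2s\tau JV,\qquad\Lambda^TM'\Lambda-\wt M\le s(\mathcal E+O(s))I.$$
Locally $\wt f$ is a smooth function of $(\xi,f)$, with positive derivative in $f$. By the chain rule, $(\wt v,\wt M)$ corresponds to a limiting subjet $(v,M)$ of $f$, with
$$\wt v=(1-\iota sm)v+O(sm/K),\qquad\wt M=(1-\iota sm)M-\tfrac{sm}{10}\,v\otimes v+O(sm/K).$$
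The equation gives $B:=-M+q(v)\in\overline\Sigma$ and $B':=-M'+q(v')\notin\Sigma$.

Now $\Lambda^Tq(v')\Lambda=q(\Lambda^Tv')$, and
$$\Lambda^Tv'-v=s\big((a-\iota m)V+(4\tau-b)JV\big)+O(sm/K+s^2).$$
The derivatives of $q$ at $V$ in the directions $V$ and $JV$ are $2q(V)$ and $2P$, where $P=V\otimes JV+JV\otimes V$. Combining these relations,
$$\frac{\Lambda^TB'\Lambda-(1-\iota sm)B}s\ge(2a-\iota m)q(V)+\frac m{10}V\otimes V+2(4\tau-b)P-\Big(\mathcal E+\frac{Cm}K+Cs\Big)I.$$
Choose $a$ with $2a-\iota m=-m/20$, and $b=4\tau-\frac m{40}\operatorname{sgn}\tau$. Since $V\otimes V+JV\otimes JV\pm P\ge0$, the right side is at least
$$m\Big(\frac{|V|^2}{40}+\frac{|\tau|}{10}-\frac{16|V|^2}{Km}-Cm-\frac CK\Big)I-CsI.$$
By \eqref{range} we have $Km\ge K^{1/4}/20$, $\ |V|^2+|\tau|\ge\frac18K^{-1/2}$ and $m\le CK^{-11/20}$. So this matrix is positive definite if $K$, and then $j$, are large. By \eqref{cone}, $\Lambda^TB'\Lambda\in\Sigma$. As $\Lambda$ is a positive multiple of an element of $\Un$, we get $B'\in\Sigma$, a contradiction. $\qquad\Box$

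\section{\textbf{Proof of Theorem \ref{B}}}\label{secB}

If $A\in\Sigma$, averaging over $\Un$ gives $s_1(A)I\in\Sigma$, and hence $\tr A>0$. In particular $A_*\notin\overline\Sigma$.

\begin{lem}\label{C2}
Let $w\in\mathcal C^4(D_1)$ satisfy $M^{-1}\le w\le M$ and $|\Hg w|+|w_t|\le M$. Assume that $\cA[w]\in\Sigma$ and that $\cF(\cA[w])$ is constant. Then in $D_{1/4}$ the Euclidean hessian of $w$ is bounded above, and $|\Hs w|$ is bounded, by a constant $C(n,M)$.
\end{lem}

\textbf{Proof:} For $(V,\psi)\in\R^{2n}\times\R$ let
$$\mathcal B(V,\psi)=\ip{\Hs w\,V}V+2\psi\ip V{\Hg w_t}+\psi^2w_{tt}.$$
This is the Euclidean hessian of $w$, written in the left invariant frame. Let $\gamma,\delta\in(0,1)$ be small constants, depending only on $n$ and $M$. Put $\lambda=\Lambda(2^{-4}-\Hn\xi^4)^{-2}$, where $\Lambda\ge0$ is the least number such that
\begin{equation}\label{touch}
\mathcal B(V,\psi)\le\lambda|V|^2+\gamma\lambda^2\psi^2\qquad\text{in }D_{1/2},\text{ for all }(V,\psi).
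\end{equation}
By \eqref{Aw} we have $\Delta_Hw\ge0$, and so $|\Hs w|\le C\lambda$. It suffices to bound $\Lambda$.

Suppose that $\Lambda$ is large. Equality holds in \eqref{touch} for some $(V_0,\psi_0)\ne0$ at an interior point, which we translate to the origin. There
\begin{equation}\label{first}
\Hs w\,V_0+\psi_0\Hg w_t=\lambda V_0,\qquad|\Hg\lambda|\le C\Lambda^{-1/2}\lambda^{3/2},\qquad|\Hs\lambda|\le C\Lambda^{-1}\lambda^2.
\end{equation}
Let $A=\cA[w](0)$. The convex set $\{\cF\ge\cF(A)\}$ is stable under adding nonnegative matrices, and has $A$ on its boundary. So there is $F\ge0$, with $\tr F=1$, such that $\tr F(A'-A)\ge0$ for all $A'$ in this set. Define
$$L\varphi=\frac d{d\e}\Big|_{\e=0}\tr\big(F\cA[w+\e\varphi](0)\big)=\tfrac12\tr\big(F\Hs\varphi(0)\big)+O\big(|\Hg\varphi(0)|+|\varphi(0)|\big).$$
Let $\cV$ generate a one--parameter group $g_\e$ of compositions of left translations and rotations. Then $\tr(F\cA[w\circ g_\e](0))$ has a minimum at $\e=0$. Differentiating \eqref{Aw} twice, and using $N(v)\ge\frac18|v|^2I$, we get
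\begin{equation}\label{jac}
L(\cV w)=0,\qquad L(\cV^2w)\ge\frac1{4w}\Big|\Hg\cV w-\frac{\cV w}w\Hg w\Big|^2.
\end{equation}

Left translations are generated by $\partial_t$ and by the components of $\wt\nabla=\Hg-4Jz\,\partial_t$. Let $b=\delta\gamma\lambda\psi_0$, and take
$$\cV=\ip{V_0}{\wt\nabla}+\psi_0\partial_t+b\ip{Jz}{\nabla_z}=\ip V{\Hg}+\psi\,\partial_t,$$
where now $V=V_0+bJz$ and $\psi=\psi_0+4\ip{JV_0}z-2b|z|^2$. Since $\Hg\psi=4JV$, one has $\cV^2w=\mathcal B(V,\psi)+b\ip{JV}{\Hg w}$. By \eqref{touch} and the equality at the origin,
\begin{equation}\label{LZ}
L(\cV^2w)\le L\big(\lambda|V|^2+\gamma\lambda^2\psi^2\big)+bL\ip{JV}{\Hg w}.
\end{equation}

Let $\Theta=\lambda^2|V_0|^2+\lambda^3\psi_0^2$, and let $o(\Theta)$ refer to $\Lambda\to\infty$. By \eqref{first} we have $\Hg\cV w(0)=\lambda V_0+O(|V_0|+|b|)$. So \eqref{jac} and \eqref{first} give, with $c=c(M)>0$,
\begin{align*}
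L(\cV^2w)&\ge c\lambda^2|V_0|^2-o(\Theta),\\
L\big(\lambda|V|^2+\gamma\lambda^2\psi^2\big)&\le\lambda b^2+\gamma\lambda^2\big(16|V_0|^2-4b\psi_0\big)+o(\Theta).
\end{align*}
Next, $\ip{JV}{\Hg w}=\ip{JV}{\wt\nabla w}+4\ip{V_0}zw_t$, and $L$ annihilates $\wt\nabla w$ and $w_t$. By \eqref{first}, $|\psi_0\Hg w_t|\le C\lambda|V_0|$. Hence
$$\big|bL\ip{JV}{\Hg w}\big|\le C|b|\big(|b|\lambda+|V_0|(1+|\Hg w_t|)\big)\le C\lambda b^2+C\gamma\lambda^2|V_0|^2+o(\Theta).$$
Inserting these three estimates into \eqref{LZ} yields
$$(c-C\gamma)\lambda^2|V_0|^2+(4\delta-C\delta^2)\gamma^2\lambda^3\psi_0^2\le o(\Theta).$$
For small $\gamma$ and $\delta$, this bounds $\Lambda$. $\qquad\Box$

\medskip
\textbf{Proof of Theorem \ref{B}:} As in \cite{Li}, we derive the gradient bound from the degenerate Liouville theorem. Let $R=1$ and $m[f]=(|\Hg f|^2+|f_t|)^{1/2}$. Suppose that the maximum of $(\frac34-\Hn\xi)m[f_j]$ tends to infinity along a sequence of solutions. Let $\xi_j$ be a maximum point, let $r_j=1/m[f_j](\xi_j)\to0$, and set $\hat f_j=f_j(\xi_j\circ\delta_{r_j}\cdot)-f_j(\xi_j)$.

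Then $m[\hat f_j](0)=1$. On balls exhausting $\h^n$ we have $m[\hat f_j]\le2$ and $0<\cF(B[\hat f_j])\le r_j^2$. A subsequence therefore converges locally uniformly to an entire viscosity solution of $B[f]\in\partial\Sigma$, which vanishes by Theorem \ref{A}. The functions $e^{-2\hat f_j}$ thus tend to $1$, and by Lemma \ref{C2} they are uniformly semiconcave near the origin. So their Euclidean gradients at the origin tend to zero, contradicting $m[\hat f_j](0)=1$.

This bounds $m[f]$ in $D_{5/8}$. For $\xi\in D_{1/2}$, we conclude by applying Lemma \ref{C2} to $w(\xi\circ\delta_{1/8}\cdot)/w(\xi)$. $\qquad\Box$

\section{\textbf{Proof of Theorem \ref{C}}}\label{secC}

Averages of characteristic polynomials over the full orthogonal group are known to have real roots, see \cite{MSS}. For the subgroup $\Un$ we use a maximum principle, which proves the following stronger statement.

\begin{pro}\label{stable}
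If $A$ is a complex symmetric $2n\times2n$ matrix with $\im A>0$, then $s_n(A)\ne0$.
\end{pro}

\textbf{Proof:} Let $\tau_0=I_2$, and let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices. Thus $J=i\tau_2\otimes I_n$ and $\tau_3=\operatorname{diag}(1,-1)$. Define
\begin{equation}\label{Psi}
\Psi(c,s,r)=\int_{\Un}\det\big(O^TAO+(c\tau_0+s\tau_2+r\tau_3)\otimes I_n\big)\,dO.
\end{equation}
Transposition shows that $\Psi$ is even in $s$, and conjugation by $J$ shows that it is even in $r$. So $\Psi$ is a polynomial in $c$, $s$ and $c^2-s^2-r^2$, even in $s$. The singular value decomposition of $c\tau_0+s\tau_2+r\tau_3$ and Hadamard's inequality give
$$|\Psi|\le C\big(1+|c|+|s|+|c^2-s^2-r^2|\big)^n,$$
so this polynomial has degree at most $n$. Hence there is a homogeneous polynomial $H$ of degree $n$ in $x=(x_0,x_1,x_2,x')\in\C^3\times\C^3$ such that
$$H(1,c,c^2-s^2-r^2,x')=\Psi(c,s,r)\qquad\text{whenever }s^2=x'\cdot x'.$$

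Let $\mathfrak q=x_1^2-x_0x_2-x'\cdot x'$, which equals $r^2$ at these points. Write $H=x_0^n\Psi(x_1/x_0,s/x_0,\sqrt{\mathfrak q}/x_0)$. At $x_0=1$, the chain rule and Euler's relation give
$$(\partial_{x_1}^2-4\partial_{x_0}\partial_{x_2}-\Delta_{x'})H=\Psi_{cc}-\Psi_{ss}-\frac2s\Psi_s-\Psi_{rr}+\frac{2n+3}r\Psi_r.$$
This vanishes by Lemma \ref{pde}. In the coordinates
$$\alpha=x_1+\tfrac i2(x_0-x_2),\qquad\beta=x_1-\tfrac i2(x_0-x_2),\qquad y=\big(\tfrac12(x_0+x_2),x'\big),$$
we thus have $\mathfrak q=\alpha\beta-y\cdot y$ and $4H_{\alpha\beta}=\Delta_yH$.

We check the other hypothesis of Lemma \ref{grace}. The Hermitian form appearing there is $\mathfrak h=|x_1|^2-\re x_0\bar x_2-|x'|^2$. If $\mathfrak q=0$ and $\mathfrak h>0$, then $x_0\ne0$. After scaling,
$$x=(1,c,c^2-s^2,x'),\qquad s^2=x'\cdot x',\qquad\mathfrak h=2\big((\im c)^2-|\im x'|^2\big).$$
The cone $\mathcal L$ of Lemma \ref{grace} corresponds to the component $\im c>|\im x'|$. On it, $H(x)=\det(A+M)$ with $M=(c\tau_0+s\tau_2)\otimes I_n$. The matrix $M$ is normal, and its eigenvalues $c\pm s$ lie in the upper half plane because $|\im s|\le|\im x'|$. Therefore $(A+M)^{-1}$ is bounded independently of $x$, and so is $(iI+M)(A+M)^{-1}$. Since $|x'|^2\le|s|^2+2|c|^2$, we conclude that
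$$|H(x)|\ge\delta\,|(i+c+s)(i+c-s)|^n\ge\delta'|x|^n,$$
where $\delta,\delta'>0$ depend only on $A$.

By Lemma \ref{grace}, $H\ne0$ at $(\alpha,\beta,y)=(1,\zeta,0)$ for $0<\zeta<1$. As $\zeta\to1$, this value tends to the value of $H$ at $x=(0,1,0,0)$, which is
$$\lim_{c\to\infty}c^{-n}\Psi(c,0,-c)=2^ns_n(A).$$
The convergence is locally uniform in $A$. Since $s_n(iI)\ne0$, Hurwitz's theorem on the domain $\{\im A>0\}$ completes the proof. $\qquad\Box$

\medskip
\textbf{Proof of Theorem \ref{C}:} If $A$ is real, Proposition \ref{stable} shows that $s_n(A+\lambda I)$ has only real roots. By \eqref{sk},
$$s_k(A+\lambda I)=\sum_{j=0}^k\binom kjs_j(A)\lambda^{k-j},$$
which is a multiple of a derivative of $s_n(A+\lambda I)$. So $s_k$ is hyperbolic with respect to $I$, with hyperbolicity cone $\Sigma_k$. By G\aa rding's theorem \cite{Ga}, $\Sigma_k$ is convex and $s_k^{1/k}$ is concave on it. By \eqref{sk}, $s_k$ is invariant and $\Sigma_k$ contains all positive definite matrices. $\qquad\Box$

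\begin{lem}\label{newton}
Let $A\in\Sigma_k$ with $s_k(A)=1$, and let $F=Ds_k(A)\in\mathcal S^{2n\times2n}$. Put $E=A-I$, and let $\mathring A$ be the trace free part of $A$. Then
$$s_1(A)\ge1,\qquad F\ge\frac I{\tr A},\qquad\alpha:=\tr FEA\ge\frac{|\mathring A|^2}{\tr A},\qquad\beta:=-\tr FE\ge0.$$
\end{lem}

\textbf{Proof:} Maclaurin's inequalities for $\mu(A)$ give $s_1\ge1$ and $s_{k-1}\ge1$. Since $\tr FA=k$ and $\tr F=ks_{k-1}$, we get $\beta\ge0$.

Let $\phi_j=s_j/s_{j-1}$. If $\im A'>0$, the roots of $s_j(A'+\lambda I)$ lie in the open lower half plane, by Proposition \ref{stable} and the Gauss--Lucas theorem. The logarithmic derivative of this polynomial at $\lambda=0$ is $j/\phi_j(A')$, and so $\im\phi_j(A')>0$. Consequently $D\phi_j(A)\ge0$.

If $A$ is invertible, the real rational function $g(\lambda)=-1/\phi_j\big((A^{-1}-\lambda I)^{-1}\big)$ preserves the upper half plane, and $g(\lambda)/\lambda\to1$ at infinity. Thus $g(\lambda)=\lambda+b-\sum c_i/(\lambda-\lambda_i)$, with $c_i\ge0$ and $\lambda_i$ real, and so $g'(0)\ge1$. This means that $\tr(D\phi_j(A)A^2)\ge\phi_j(A)^2$. By continuity the inequality holds on all of $\Sigma_k$.

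Now $F=\sum_{j\le k}D\phi_j/\phi_j$, and the first summand is $I/\tr A$. This gives the lower bound on $F$. It also gives
$$\tr FA^2\ge\frac{|\mathring A|^2}{\tr A}+\sum_{j\le k}\phi_j\ge\frac{|\mathring A|^2}{\tr A}+k,$$
because $\phi_1\cdots\phi_k=1$. $\qquad\Box$

\section{\textbf{Proof of Theorem \ref{D}}}\label{secD}

By Lemma \ref{smooth}, solutions of \eqref{eq} are smooth. We use the notation of section \ref{frame} and of Lemma \ref{newton}, and we write $F(V,V')=\ip{FV}{V'}$ and $|V|_F^2=F(V,V)$. Constants in this section depend only on $n$.

\subsection{\textbf{A divergence identity}}

\begin{lem}\label{divF}
For every smooth positive $u$, the matrix $F=Ds_k(A^u)$ satisfies $\sum_i(\nabla_iF)e_i=0$ and $\tr FAJ=0$. If $s_k(A^u)$ is constant, then also
$$\dv(FG)=0,\qquad\sum_i(\nabla_iA)Fe_i=3JFG.$$
\end{lem}

\textbf{Proof:} We compute at a point, in a unitary frame which is parallel there. For $O\in\Un$, the form $\ip{J\cdot}\cdot$ vanishes on the span of $Oe_1,\dots,Oe_k$. By \eqref{cod}, the trilinear form $\ip{(\nabla_VA)V'}{V''}$ is totally symmetric on this span. So the cofactor matrix of $[O^TAO]_k$ is divergence free, exactly as for a Euclidean hessian. Integrating in $O$ proves the first identity. The second follows from the invariance of $s_k$ under conjugation by $e^{\e J}$.

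If $s_k(A)$ is constant, then $\tr F\nabla A=0$ in all directions. Since $SJ-AJA$ is antisymmetric, \eqref{codT} gives $\dv(FG)=0$. Finally, \eqref{cod} gives $\sum_i\ip{(\nabla_iA)V}{Fe_i}=-3F(G,JV)$ for every $V$. $\qquad\Box$

\begin{rem}\label{var}
Under a compactly supported variation $\varphi$ of $f$, the variation of $A$ is the symmetric part of $-\nabla\nabla\varphi-2\varphi A$. By Lemma \ref{divF}, the variation of $\int s_k\,dm$ is $(Q-2k)\int\varphi\,s_k\,dm$. So \eqref{eq} is an Euler--Lagrange equation.
\end{rem}

Fix a vector $\ee$ with $\kappa:=-(\ee,\ee)\ge0$, and write
$$\ee=\bar b\,\X+\bar a\,\Y-\Z p,\qquad c=a+b,\qquad h=\im(c\bar a).$$
Thus $a,b,c$ are complex functions, $p$ is $\C^n$--valued, and $2\re a\bar b=|p|^2+\kappa$. Let $\mathcal D=d-i\varpi$ on $a,b,c$, and $\mathcal D=\nabla+i\varpi$ on $p$. For horizontal $V$, the equation $d\ee=0$ and \eqref{str} give
\begin{equation}\label{abc}
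\mathcal D_Va=\ic Vp,\qquad\mathcal D_Vc=-\ic{EV}p+ia\ip GV,\qquad\mathcal D_Vp=\bar bV-\bar aAV.
\end{equation}
It follows that
\begin{equation}\label{dh}
\nabla|a|^2=2ap,\qquad\dv(Jap)=2nh,\qquad\nabla h=|a|^2G-EJ(ap)-J(cp).
\end{equation}

\begin{pro}\label{JL}
Let $u$ solve \eqref{eq}, and let $W=F\big(3hG-E(cp)\big)$. Then $\cQ:=\dv W$ satisfies
\begin{equation}\label{Q}
\cQ\ge\frac14|a|^2|G|_F^2+\Big(\frac{|p|^2}{22}+\frac\kappa2\Big)\tr FE^2+\alpha|a|^2+\beta|b|^2.
\end{equation}
In particular $\cQ\ge0$ and $|W|^2\le C|c|^2(\tr F)\,\cQ$.
\end{pro}

\textbf{Proof:} By Lemma \ref{divF},
$$\cQ=3F(G,\nabla h)+3F(G,J(cp))-\sum_i\ip{EFe_i}{\nabla_i(cp)}.$$
By \eqref{abc},
$$\nabla_i(cp)=-(Ep)_i\,p-(EJp)_i\,Jp+G_iJ(ap)+c\bar b\,e_i-c\bar a\,Ae_i.$$
The imaginary parts of $c\bar b$ and $c\bar a$ do not contribute, since $\tr FEJ=\tr FEJA=0$. By \eqref{dh} the terms $F(G,J(cp))$ cancel, and we obtain
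$$\cQ=3|a|^2|G|_F^2-4F\big(G,EJ(ap)\big)+|Ep|_F^2+|EJp|_F^2+\alpha\re c\bar a+\beta\re c\bar b.$$
As $\alpha+\beta=\tr FE^2$, the last two terms add up to
$$\alpha|a|^2+\beta|b|^2+\tfrac12(|p|^2+\kappa)\tr FE^2.$$
Write $ap=|a|p'$, where $p'$ is a unimodular multiple of $p$. Put $\ell_1=|a||G|_F$ and $\ell_2=|EJp'|_F$. Then $\ell_2^2\le|Ep|_F^2+|EJp|_F^2$ and $\ell_2^2\le|p|^2\tr FE^2$. Now \eqref{Q} follows from
$$3\ell_1^2-4\ell_1\ell_2+\ell_2^2\ge\tfrac14\ell_1^2-\tfrac5{11}\ell_2^2.$$
The last assertion follows from Lemma \ref{newton} and $|h|\le|a||c|$. $\qquad\Box$

\subsection{\textbf{The bubbles are isolated}}

For $k=1$ and $n\ge2$ the next statement is due to J. Li \cite{JLi}, and the barycentre argument in Step 2 is adapted from there.

\begin{lem}\label{iso}
If entire solutions $u_j$ of \eqref{eq} converge locally uniformly to a bubble, then $u_j$ is a bubble for all large $j$.
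\end{lem}

\textbf{Proof:} We may assume that the limit is $U$. We identify $\h^n\cup\{\infty\}$ with the CR sphere, with measure $dm_0=U^{2+2/n}d\xi$ and sublaplacian $\Delta_0\psi=U^{-2-2/n}\Hg\cdot(U^2\Hg\psi)$.

We recall some standard facts, see \cite{FL}. The eigenvalue of $-\Delta_0$ on spherical harmonics of bidegree $(l,l')$ is $8ll'+4n(l+l')$. So the kernel $\mathcal K$ of $\Delta_0+4n$ consists of the linear functions on the sphere. These are the derivatives at $U$ of the family of bubbles, divided by $U$. The Green operator of $-\Delta_0+2n^2$ has a kernel bounded below by a positive constant, and it maps finite measures compactly into $L^1$.

\emph{Step 1: a nonnegative measure.} Write $u_j=U(1+\psi)$, and fix a cutoff $\chi_0\ge0$ equal to $1$ on $D_1$. After translations and dilations tending to the identity, we may assume that
\begin{equation}\label{orth}
\int\chi_0\psi\ell\,dm_0=0\qquad\text{for all }\ell\in\mathcal K.
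\end{equation}
Indeed, with $U$ in place of $u_j$ these integrals define a local diffeomorphism of the $2n+2$ parameters, so degree theory applies.

By the Riesz representation theorem \cite{BLU}, the positive superharmonic function $u_j$ is the potential of $-\Delta_Hu_j$ plus a nonnegative constant. On the sphere, this says that $1+\psi$ is the Green potential of a finite nonnegative measure; the constant corresponds to an atom at $\infty$. Hence, by \eqref{trace},
$$\nu:=(-\Delta_0-4n)\psi=2n^2\Big(s_1(A)(1+\psi)^{1+\frac2n}-1-\big(1+\tfrac2n\big)\psi\Big)dm_0+\nu_\infty\delta_\infty,$$
with $\nu_\infty\ge0$. Since $s_1(A)\ge1$, the measure $\nu$ is nonnegative. Let $\|\nu\|$ be its mass. The Fredholm alternative and \eqref{orth} give $\|\psi\|_{L^1}\le C\|\nu\|$. Let $\e_j=\sup_{D_4}|\psi|$, which tends to $0$. Testing the equation for $\psi$ with a cutoff times $\psi$, we obtain
\begin{equation}\label{en}
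\int_{D_3}\big(\psi^2+|\Hg\psi|^2\big)\,d\xi\le C\e_j\|\nu\|.
\end{equation}

\emph{Step 2: the barycentre.} The measure $\nu$ annihilates $\mathcal K$. In particular it annihilates
$$\ell_0=\frac{1-\Hn\xi^4}{(1+|z|^2)^2+t^2}.$$
We have $\ell_0\le1$ everywhere and $\ell_0\le-\frac12$ outside $D_2$. Thus $\|\nu\|=\int(1+2\ell_0)\,d\nu\le3\nu(D_2)$. By Theorem \ref{B}, $|E|\le C$ in $D_4$. Expanding $s_k(I+E)=1$ then gives $s_1(A)-1\le C|E|^2$. Therefore
\begin{equation}\label{bary}
\|\nu\|\le C\int_{D_2}\big(\psi^2+|E|^2\big)\,d\xi.
\end{equation}

\emph{Step 3: a Caccioppoli inequality.} We use Proposition \ref{JL} with $\ee=(\sqrt2,0,1/\sqrt2)$. Then $\kappa=2$ and $|a|=(1+\psi)^{1/n}$. In $D_4$, Theorem \ref{B}, Lemma \ref{newton} and \eqref{dh} give
\begin{gather*}
|c|\le C,\qquad|p|\le C|\Hg\psi|,\qquad|\nabla h|\le C(|G|+|p|),\\
|E|^2+|G|^2\le C\cQ,\qquad|W|\le C(|h||G|+|p||E|).
\end{gather*}
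Let $\chi$ be a cutoff supported in $D_3$ and equal to $1$ on $D_2$. We test $\dv W=\cQ$ with $\chi^4$, and $\dv(Jap)=2nh$ with $\chi^2h$. By Young's inequality,
$$\int\chi^4\cQ\,dm\le C\int\chi^2(h^2+|p|^2)\,dm\le C\int\chi^2|p||G|\,dm+C\int_{D_3}|p|^2\,dm.$$
The term containing $G$ can be absorbed on the left, and so
$$\int_{D_2}|E|^2\,d\xi\le C\int_{D_3}|\Hg\psi|^2\,d\xi.$$
Together with \eqref{en} and \eqref{bary}, this gives $\|\nu\|\le C\e_j\|\nu\|$. Hence $\nu=0$ and $\psi=0$ for large $j$. $\qquad\Box$

\subsection{\textbf{Conclusion of the proof}}

For an entire solution we define the length scale
$$\rho(\xi)=\min_{\eta\in\h^n}\max\big\{d_H(\xi,\eta),\,e^{-f(\eta)}\big\}.$$
This function is positive and $1$--Lipschitz, and $e^f\le1/\rho(\xi)$ in $D_{\rho(\xi)}(\xi)$. By Theorem \ref{B},
\begin{equation}\label{scale}
e^{2f}+|\Hg f|^2+|\Hg^2f|\le C\rho^{-2}\qquad\text{in }\h^n.
\end{equation}
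To \emph{normalize at} $\xi$ means to replace $f$ by $f(\xi\circ\delta_{\rho(\xi)}\cdot)+\log\rho(\xi)$. The result is a solution with $\rho(0)=1$.

We call $\xi$ a \emph{$K$--good} point if $\rho\ge\rho(\xi)/2$ in $D_{K\rho(\xi)}(\xi)$. For every $\xi$ there is a $K$--good point $\xi'$ with
\begin{equation}\label{good}
\rho(\xi')\le\rho(\xi),\qquad d_H(\xi,\xi')\le2K\rho(\xi).
\end{equation}
This is the doubling argument of \cite{PQS}. As long as the current point is not good, we move to a point of its ball where $\rho$ is less than half as large. The process stops, because $\rho$ is bounded away from zero on bounded sets.

\begin{lem}\label{quant}
Let $\Phi=e^{(Q+2)f}|\mathring A|^2/\tr A$. There are $K\ge1$ and $\delta>0$ such that, for every entire solution which is not a bubble and every $K$--good point $\xi$,
$$\int_{D_{K\rho(\xi)}(\xi)}\Phi\,d\eta\ge\delta\,\rho(\xi)^{-2}.$$
\end{lem}

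\textbf{Proof:} Otherwise, after normalizing, there are entire solutions $u_j$ which are not bubbles, with $\rho_j(0)=1$, $\rho_j\ge\frac12$ in $D_j$ and $\int_{D_j}\Phi_j\to0$. Each $f_j$ is nonnegative at some point of $\overline{D_1}$. By \eqref{scale}, along a subsequence $f_j\to f$ and $\Hg f_j\to\Hg f$ locally uniformly, while $A^{u_j}$ is locally bounded.

The trace free part of $A^{u_j}$ tends to $0$ in $L^2_{loc}$, so by \eqref{eq} $A^{u_j}\to I$ in $L^2_{loc}$. Thus $\Hs f=q(\Hg f)-e^{2f}I$ in the sense of distributions. Taking the trace, $u=e^{nf}$ solves the CR Yamabe equation, and so it is smooth by the estimates of \cite{FS}. By Lemma \ref{umb} it is a bubble, which contradicts Lemma \ref{iso}. $\qquad\Box$

\medskip
\textbf{Proof of Theorem \ref{D}:} Suppose that $u$ is not a bubble, and normalize it at any point. We use Proposition \ref{JL} with $\ee=\Y_0$. Then $a=e^f$ and $b=e^{-f}(\frac12|\Hg f|^2-2if_t)$, and $\Phi\,d\xi\le\cQ\,dm$ by Lemma \ref{newton}. By \eqref{scale},
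$$|c|\le Ce^{-f}\rho^{-2},\qquad\tr F\le C(e^f\rho)^{2-2k}.$$
Let $\chi$ be a cutoff supported in $D_{2R}$, equal to $1$ on $D_R$, with $|\Hg\chi|\le C/R$. Testing $\dv W=\cQ$ with $\chi^2$ gives
\begin{equation}\label{up}
\begin{aligned}
\int_{D_R}\Phi\,d\xi&\le C\int|\nabla\chi|^2|c|^2\tr F\,dm\\
&\le\frac C{R^2}\int_{D_{2R}}(e^f\rho)^{2n-2k}\rho^{-Q}\,d\xi\le\frac C{R^2}\int_{D_{2R}}\rho^{-Q}\,d\xi,
\end{aligned}
\end{equation}
since $e^f\rho\le1$ and $k\le n$.

Now let $R\ge1$ and $\xi\in D_R$, so that $\rho(\xi)\le2R$. Let $K$ be as in Lemma \ref{quant} and $\xi'$ as in \eqref{good}. Every $\eta\in D_{K\rho(\xi')}(\xi')$ lies in $D_{7KR}$, and satisfies $\rho(\eta)\ge\rho(\xi')/2$ and $\rho(\eta)+d_H(\xi,\eta)\le C\rho(\xi)$. Lemma \ref{quant} then yields
$$\rho(\xi)^{-Q-2}\le C\int_{D_{7KR}}\frac{\rho(\eta)^2\,\Phi(\eta)}{\big(\rho(\eta)+d_H(\xi,\eta)\big)^{Q+2}}\,d\eta.$$
Integrating in $\xi$, we get $\int_{D_R}\rho^{-Q-2}\le C\int_{D_{7KR}}\Phi$. Set
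$$\mathcal I(R)=R^2\int_{D_R}\rho^{-Q-2}\,d\xi,\qquad M=14K,\qquad\vartheta=\frac Q{Q+2}.$$
By \eqref{up} and H\"older's inequality,
\begin{equation}\label{iter}
\mathcal I(R)\le C_1\,\mathcal I(MR)^\vartheta\qquad\text{for all }R\ge1,
\end{equation}
where $C_1\ge1$ does not depend on the point of normalization.

Fix $R\ge1$ and $N\in\mathbf N$, and normalize at an $M^NR$--good point. Then $\mathcal I(M^NR)\le C(M^NR)^{Q+2}$. Moreover $\mathcal I(R)\ge R^2/C$, since $\rho\le2$ in $D_1$. Iterating \eqref{iter} $N$ times gives
$$R^2\le C\,C_1^{1/(1-\vartheta)}\big(C(M^NR)^{Q+2}\big)^{\vartheta^N}.$$
Letting $N\to\infty$, and then $R\to\infty$, we reach a contradiction. $\qquad\Box$

\section{\textbf{Appendix}}\label{app}

Here we prove the two lemmas used in section \ref{secC} and the regularity statement used in section \ref{secD}.

\begin{lem}\label{pde}
The polynomial \eqref{Psi} satisfies
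$$\Psi_{cc}-\Psi_{ss}-\frac2s\Psi_s-\Psi_{rr}+\frac{2n+3}r\Psi_r=0.$$
\end{lem}

\textbf{Proof:} Let $B$ be the matrix under the determinant in \eqref{Psi}. We may assume that $B$ is invertible, and we write $B^{-1}=\sum_{l=0}^3\tau_l\otimes\Gamma_l$. Recall that the second derivative of $\det$ at $B$ in a direction $X$ is
$$\partial_X^2\det=\big((\tr B^{-1}X)^2-\tr(B^{-1}XB^{-1}X)\big)\det.$$
Let $\partial_l=\partial_{\tau_l\otimes I_n}$ and $(\epsilon_0,\dots,\epsilon_3)=(1,1,-1,-1)$, so that $\tau_1\tau_l\tau_1=\epsilon_l\tau_l$. Let $S$ run over an orthonormal basis of $\mathcal S^{n\times n}$. Since $\sum_SS_{ab}S_{cd}=\frac12(\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})$, we find
\begin{align*}
\frac1\det\sum_S\partial^2_{\tau_1\otimes S}\det&=2\tr\Gamma_1^2-\sum_l\epsilon_l(\tr\Gamma_l)^2-\Xi,\qquad\Xi:=\tr\Big(\Gamma_0\Gamma_0^T-\sum_{l\ge1}\Gamma_l\Gamma_l^T\Big),\\
\frac1\det\sum_l\epsilon_l\partial_l^2\det&=4\sum_l\epsilon_l(\tr\Gamma_l)^2-8\tr\Gamma_1^2.
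\end{align*}
From $B-B^T=2s\,\tau_2\otimes I_n$ we get $B^{-T}-B^{-1}=2sB^{-1}(\tau_2\otimes I_n)B^{-T}$. Multiplying by $\tau_2\otimes I_n$ and taking the trace gives $\partial_2\det=-2s\,\Xi\det$. Hence
\begin{equation}\label{cap}
\sum_S\partial^2_{\tau_1\otimes S}\det=-\frac14\sum_l\epsilon_l\partial_l^2\det+\frac1{2s}\partial_2\det.
\end{equation}

The function $\widehat\Psi(M)=\int\det(O^TAO+M)\,dO$ is invariant under conjugation by $\exp(\frac\e2i\tau_2\otimes S)\in\Un$. This conjugation fixes $\tau_0\otimes I_n$ and $\tau_2\otimes I_n$, and it takes $\tau_3\otimes I_n$ to $\tau_3\otimes\cos\e S\pm\tau_1\otimes\sin\e S$. Differentiating twice in $\e$, we obtain $r\,\partial^2_{\tau_1\otimes S}\widehat\Psi=\partial_{\tau_3\otimes S^2}\widehat\Psi$ for every real symmetric $S$. Since $\sum_SS^2=\frac{n+1}2I_n$, this gives
$$\sum_S\partial^2_{\tau_1\otimes S}\widehat\Psi=\frac{n+1}{2r}\Psi_r,\qquad\partial_1^2\widehat\Psi=\frac1r\Psi_r.$$
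It remains to integrate \eqref{cap} over $\Un$. $\qquad\Box$

\medskip
The next lemma is in the spirit of the Grace--Walsh--Szeg\H o theorem.

\begin{lem}\label{grace}
For $x=(\alpha,\beta,y)\in\C\times\C\times\C^4$ let
$$\mathfrak q=\alpha\beta-y\cdot y,\qquad\mathfrak h=\tfrac12(|\alpha|^2+|\beta|^2)-|y|^2,\qquad\mathcal L=\{\mathfrak q=0,\ \mathfrak h>0,\ |\alpha|>|\beta|\}.$$
Let $H$ be a homogeneous polynomial of degree $n$ such that $4H_{\alpha\beta}=\Delta_yH$ and $|H|\ge\delta|x|^n$ on $\mathcal L$, with $\delta>0$. Then $H(1,\zeta,0)\ne0$ for $0<\zeta<1$.
\end{lem}

\textbf{Proof:} For $\varrho>1$ consider the closed cones $\mathcal C_\varrho=\{|\alpha|\ge|\beta|,\ \mathfrak h\ge\varrho|\mathfrak q|\}$. A nonzero point of their intersection is the limit, as $\lambda\uparrow1$, of the points $(\alpha,\lambda^2\beta,\lambda y)\in\mathcal L$. So it is not a zero of $H$.

Suppose that the conclusion fails. By compactness there is a largest $\varrho>1$ such that $H$ has a zero $x_*\ne0$ in $\mathcal C_\varrho$. Then $\mathfrak h(x_*)=\varrho|\mathfrak q(x_*)|>0$, and $H$ has no zeros in
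$$\mathcal O=\{|\alpha|>|\beta|,\ \mathfrak h>\varrho|\mathfrak q|\}.$$

On the real form $\{\beta=\bar\alpha,\ y\in\R^4\}$, the form $\mathfrak q$ has signature $(2,4)$, and $\mathfrak h$ is its Hermitian extension. The connected group $SO_0(2,4)$ preserves the equation for $H$. It also preserves $\mathcal O$, since $|\alpha|=|\beta|$ implies $\mathfrak h\le|\mathfrak q|$. As $\mathfrak h(x_*)>|\mathfrak q(x_*)|$, the real and imaginary parts of $x_*$ span a positive plane. Using this group and complex scalings, we may therefore assume that
$$x_*=(1,\zeta,0),\qquad0<\zeta<1,\qquad\varrho=\tfrac12(\zeta+\zeta^{-1}).$$

The directions pointing into $\mathcal O$ at $x_*$ form the half space $\re\ell<0$, where $\ell=\beta-\zeta\alpha$. By Hurwitz's theorem, the lowest order Taylor term of $H$ at $x_*$ has no zeros in this half space. Being homogeneous, it is a multiple of $\ell^m$ for some $m\ge1$. It satisfies the same equation as $H$, which forces $m=1$. Thus $H_\beta\ne0$ and $\nabla_yH=0$ at $x_*$.

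The polynomial $H(1,\cdot,0)$ has at most $n-1$ roots $\zeta_j$ besides $\zeta$. They satisfy $|\zeta_j|\ge\zeta$, so that $\re\frac\zeta{\zeta-\zeta_j}\le\frac12$. By Euler's relation, at $x_*$,
$$\re\frac{H_{\alpha\beta}}{H_\beta}=n-1-\re\frac{\zeta H_{\beta\beta}}{H_\beta}=n-1-2\sum_j\re\frac\zeta{\zeta-\zeta_j}\ge0.$$
On the other hand, for small real $\e$ there is a zero $(1,\beta_\e,\e e_j)$ of $H$ with $\beta_\e=\zeta+\gamma_j\e^2+O(\e^3)$, where $\gamma_j=-H_{y_jy_j}/(2H_\beta)$. It does not belong to $\mathcal O$, and so
$$\tfrac12(1+|\beta_\e|^2)-\e^2\le\varrho\,|\beta_\e-\e^2|.$$
The terms of order $\e^2$ give $(\varrho-\zeta)\re\gamma_j\ge\varrho-1>0$. Hence $\re(\Delta_yH/H_\beta)<0$ at $x_*$, contradicting $4H_{\alpha\beta}=\Delta_yH$. $\qquad\Box$

\begin{lem}\label{smooth}
Positive $\mathcal C^2$ solutions of \eqref{eq} are smooth.
\end{lem}

\textbf{Proof:} Let $S^{2,p}$ be the Folland--Stein space of functions with two horizontal derivatives in $L^p$. We use the interior estimate of Bramanti and Brandolini \cite{BB},
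$$\|\varphi\|_{S^{2,p}(\Omega')}\le C\big(\|\tr(M\Hs\varphi)\|_{L^p(\Omega)}+\|\varphi\|_{L^p(\Omega)}\big),\qquad\Omega'\Subset\Omega,\quad1<p<\infty.$$
It holds for continuous positive definite $M$, and $C$ depends on $M$ through its ellipticity and its modulus of continuity. Bounded lower order terms may be included, by interpolation.

By Lemma \ref{newton}, the difference quotients of $f$ along left translations solve linear equations of this kind, with locally uniform bounds. So the right invariant derivatives of $f$, which commute with $\Hg$, lie in $S^{2,p}_{loc}$ for every $p<\infty$. Suppose that this holds for all right invariant derivatives up to order $m\ge1$. Those of order $m$ solve the linearized equation, with coefficients and right side in $W^{1,p}_{loc}$ for every $p<\infty$. Taking difference quotients again gives the statement for $m+1$. Hence $f\in\mathcal C^\infty$. $\qquad\Box$

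\begin{thebibliography}{99}

\bibitem{BCM} E. Barbosa, L.G. Carneiro, M. Montenegro, \emph{The $k$-Yamabe problem on CR manifolds}, arXiv:1205.1840.

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli, F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem{BB} M. Bramanti, L. Brandolini, \emph{$L^p$ estimates for nonvariational hypoelliptic operators with VMO coefficients}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CLMR} G. Catino, Y.Y. Li, D.D. Monticelli, A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, arXiv:2310.10469.

\bibitem{CGY} S.-Y.A. Chang, M. Gursky, P. Yang, \emph{An a priori estimate for a fully nonlinear equation on four-manifolds}, J. Anal. Math. 87 (2002).

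\bibitem{CLL} B.Z. Chu, Y.Y. Li, Z. Li, \emph{Liouville theorems for conformally invariant fully nonlinear equations. I}, arXiv:2311.07542.

\bibitem{CIL} M.G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{FV} J. Flynn, J. V\'etois, \emph{Liouville-type results for the CR Yamabe equation in the Heisenberg group}, arXiv:2310.14048.

\bibitem{FS} G.B. Folland, E.M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974).

\bibitem{FL} R.L. Frank, E.H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).

\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959).

\bibitem{GW} P. Guan, G. Wang, \emph{Local estimates for a class of fully nonlinear equations arising from conformal geometry}, Int. Math. Res. Not. (2003).

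\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{JL} D. Jerison, J.M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).

\bibitem{LL1} A. Li, Y.Y. Li, \emph{On some conformally invariant fully nonlinear equations}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{LL2} A. Li, Y.Y. Li, \emph{On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe}, Acta Math. 195 (2005).

\bibitem{JLi} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.

\bibitem{Li} Y.Y. Li, \emph{Local gradient estimates of solutions to some conformally invariant fully nonlinear equations}, Comm. Pure Appl. Math. 62 (2009).

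\bibitem{LM} Y.Y. Li, D.D. Monticelli, \emph{On fully nonlinear CR invariant equations on the Heisenberg group}, J. Differential Equations 252 (2012); arXiv:1011.0092.

\bibitem{LNW} Y.Y. Li, L. Nguyen, B. Wang, \emph{Comparison principles and Lipschitz regularity for some nonlinear degenerate elliptic equations}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{LW} Y.Y. Li, B. Wang, \emph{Comparison principles for some fully nonlinear sub-elliptic equations on the Heisenberg group}, Anal. Theory Appl. 35 (2019).

\bibitem{MSS} A.W. Marcus, D.A. Spielman, N. Srivastava, \emph{Finite free convolutions of polynomials}, Probab. Theory Related Fields 182 (2022).

\bibitem{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

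\bibitem{Via} J. Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. 101 (2000).

\bibitem{Wa} B. Wang, \emph{A Liouville-type theorem for fully nonlinear CR invariant equations on the Heisenberg group}, Commun. Contemp. Math. (2022).

\end{thebibliography}

\end{document}
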